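\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Hub}{\mathcal{H}_{\mathrm{Hub}}}
\newcommand{\ph}{\varphi}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\widetilde}

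\title{Derivation of the Hubbard model from many-body Schr\"odinger dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study spin-$1/2$ fermions in a deep periodic potential in three dimensions, with a repulsive interaction whose range and scattering length are at most of the order of the tunneling amplitude. We prove that the system is described by the Hubbard model, with an on-site coupling determined by the scattering length. The approximation holds for the evolution of local observables, on average over the lattice and up to exponentially many hopping times, and for the free energy. The bounds are uniform in the volume and in the filling. They are obtained by correcting lattice observables with the two-body correlation structure.
\end{abstract}

\section{Introduction}

The Hubbard model \cite{Hub} is the basic model for strongly correlated fermions. It retains one orbital per lattice site, a hopping term, and a repulsion between two particles on the same site. Mathematical work on the model (see \cite{L}) usually takes it as given. The particles it describes move in the continuum, however, and one would like to obtain the lattice model from their Schr\"odinger equation. This question became concrete with the proposal \cite{J,Ho} to realize Hubbard models with cold atoms in a standing light wave. Such systems now serve as simulators of the model, on large lattices and far from equilibrium \cite{E}. The identification on which they rest has, to our knowledge, remained formal.

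Let $L\geq4$ be an integer, $\bT=\bR^3/L\bZ^3$ and $\Lambda=\bZ^3/L\bZ^3$. A system of $N$ fermions in an optical lattice is described on $\bigwedge^N L^2(\bT;\bC^2)$ by the operator
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N h_{x_j}+\sum_{i<j}^N V(x_i-x_j),\qquad
h=-\Delta+\sum_{i=1}^3\big(\lambda_i^2\sin^2(\pi x^i)-e_i\big)+\tau v(x).
\end{equation}
We assume $\lambda\leq\lambda_i\leq2\lambda$, with $\lambda$ large. The constant $e_i$ is the lowest Dirichlet eigenvalue of $-d^2/dx^2+\lambda_i^2\sin^2(\pi x)$ on $(-1,1)$. If $\ph_i$ is the corresponding positive normalized eigenfunction, extended by zero, the tunneling amplitudes are
\[
\tau_i=\ph_i(0)\,|\ph_i'(1)|,\qquad \tau=\max_i\tau_i .
\]
They are exponentially small in $\lambda$. The real function $v$ can model a trap or disorder; we only require $\|v\|_\infty\leq\lambda$. The interaction is
\[
V(x)=\fa^{-2}V_1(x/\fa),
\]
where $V_1\geq0$ is a fixed bounded, radial and compactly supported potential with scattering length one. Thus $V$ has scattering length $\fa$.

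For $V=0$, the passage to the lattice is the tight-binding approximation. The lowest band of $h$ is essentially spanned by the functions $\Phi_m(x)=\prod_i\ph_i(x^i-m^i)$, $m\in\Lambda$. It has a width of order $\tau$, and a gap of order $\lambda$ lies above it. This one-body problem is well understood; see \cite{HS,S3,O} and, for more recent developments, \cite{FLW,SW}.

Projecting the interaction onto the lowest band gives an on-site repulsion of strength $\int V\int\Phi_0^4$. This value is wrong by a factor independent of $\lambda$, because $V$ scatters pairs into states with momenta of order $\fa^{-1}$. In \cite{J,Ho}, one first replaces $V$ by a pseudopotential, which leads to
\begin{equation}\label{eq:U}
U=8\pi\fa\int\Phi_0^4\,dx ;
\end{equation}
see \cite{Bu} for an analysis of this formula for two particles. Since $\int\Phi_0^4$ is of order $\lambda^{3/2}$, hopping and interaction compete if $\fa$ is of order $\lambda^{-3/2}\tau$. We will assume throughout that
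\begin{equation}\label{eq:regime}
0<\fa\leq\tau .
\end{equation}
This includes every fixed positive value of $U/\tau$, as well as values up to order $\lambda^{3/2}$.

The rigorous results on interacting particles that we know of concern other regimes. Discrete nonlinear equations have been obtained from Gross--Pitaevskii theory in a periodic potential \cite{AH,PS}. Closest to our question are \cite{RS,ORS}, which treat bosons with mean-field interactions in a double well and justify a two-mode description of the ground state. For the homogeneous dilute Fermi gas, the appearance of the scattering length in the energy was proved in \cite{LSS,FGHP}. Effective Hamiltonians for extended systems have been derived when the starting point is already a lattice model with bounded local terms \cite{ADHH}.

For a fixed number of sites and a weak interaction, the Hubbard model would follow from first-order perturbation theory. There are two obstacles to this argument. First, $V$ has height $\fa^{-2}$, and all orders of its Born series contribute to \eqref{eq:U}. Second, in a large system the total energy is much larger than the band gap, so that a positive density of particles occupies higher bands, where velocities are unbounded. The propagation bounds of \cite{GNRS,HLS} for continuum fermions require smeared interactions and do not apply to \eqref{eq:HN}.

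To deal with the first obstacle, we use an idea from the dynamics of Bose gases. Boccato, Cenatiempo and Schlein \cite{BCS}, building on \cite{BdOS,ESY}, dress a condensate $\ph$ with a Bogoliubov transformation. Its kernel is the pair amplitude $N\ph^2$ multiplied by $-\omega(x-y)$, where $1-\omega$ solves a two-body scattering problem on a ball of fixed radius. The kinetic energy of this kernel cancels the singular pair-creation term in the generator of the fluctuations, and only regular terms remain. In our system there is no condensate, and the limiting dynamics is not quasi-free. The cancellation nevertheless survives if the pair amplitude is replaced by the \emph{operator} that removes two particles from a lattice site. Related fermionic transformations were used for the energy in \cite{FGHP}. We apply the correction to observables rather than to states, and only to first order, in the manner of Schrieffer and Wolff \cite{ScW}. For bosons, corrected observables appear in \cite{P} and in work of Brennecke and Kroschinsky; see \cite{LT} for an account and a recent application.

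The second obstacle is removed by the form of the resulting errors. They are bounded by local energy densities, with weights given by commutators of lattice operators. Hence we only need energy conservation for the continuum dynamics, and a propagation bound for the Hubbard model.

To state our results, let $\cH=\bigoplus_N H_N$ act on the fermionic Fock space $\cF$ over $L^2(\bT;\bC^2)$. Let $\cN$ be the particle number, and let $\fD$ be the space of vectors with finitely many non-zero components, all in $H^1$. We define the orthonormal family
\[
w_m=\sum_{n\in\Lambda}(G^{-1/2})_{mn}\Phi_n,\qquad G_{mn}=\langle\Phi_m,\Phi_n\rangle ,
\]
and denote by $c_{m\sigma}$ the annihilation operator for $w_m$ with spin $\sigma$. A \emph{lattice operator} is a polynomial in the $c_{m\sigma},c^*_{m\sigma}$. It is \emph{even} if all its monomials have even degree, and it is \emph{supported} in $X\subset\Lambda$ if it only involves sites in $X$. Lattice operators generate from the vacuum a subspace $\cF_\Lambda\subset\cF$ of dimension $4^{|\Lambda|}$. The Hubbard Hamiltonian is
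\begin{equation}\label{eq:Hub}
\Hub=\cK+U\cD,\qquad \cK=\sum_{m,n,\sigma}t_{mn}c^*_{m\sigma}c_{n\sigma},\qquad
\cD=\sum_m c^*_{m\up}c_{m\up}c^*_{m\dn}c_{m\dn}.
\end{equation}
Here $t_{mn}=-\tau_i$ if $m,n$ are neighbors in the $i$-th direction, $t_{mm}=\tau\int v\Phi_m^2$, and $t_{mn}=0$ otherwise. We write $\alpha_t(O)=e^{it\Hub}Oe^{-it\Hub}$.

In the following theorems, \eqref{eq:regime} is assumed and $\lambda\geq\lambda_0$. The constants $\lambda_0$ and $C$ depend only on $V_1$. In particular, they do not depend on $L$ or on the number of particles.

\begin{theorem}\label{thm:dyn}
Let $M\geq1$, and let $\psi\in\fD$ be normalized, with
\begin{equation}\label{eq:ass}
\langle\psi,\cH\psi\rangle\leq M\tau|\Lambda| .
\end{equation}
Set $\psi_t=e^{-it\cH}\psi$. For each $m\in\Lambda$, let $O^{(m)}$ be an even lattice operator with $\|O^{(m)}\|\leq1$, supported in the ball of radius $r$ around $m$. Then, for all $t\in\bR$,
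\[
\frac1{|\Lambda|}\sum_{m\in\Lambda}\Big|\langle\psi_t,O^{(m)}\psi_t\rangle-\langle\psi,\alpha_t(O^{(m)})\psi\rangle\Big|
\leq C\lambda^C M\,\tau^{1/2}\,(1+r+\tau|t|)^7 .
\]
\end{theorem}

Every normalized $\psi\in\cF_\Lambda$ satisfies \eqref{eq:ass} with $M=C\lambda^C$; see \eqref{eq:compress}. Thus all initial states of the Hubbard model are allowed, and they need not contain short-range correlations. For such data and fixed $r$, the error vanishes as $\lambda\to\infty$ for up to $\tau^{-\kappa}$ hopping times, with any $\kappa<1/14$. If $v=0$ and $\psi$ is translation invariant, the estimate holds at each site.

The same coupling constant governs equilibrium. For a temperature $T>0$ and a chemical potential $\mu$, let
\[
\Omega=-T\log\tr_{\cF}e^{-(\cH-\mu\cN)/T},\qquad
\Omega_{\mathrm{Hub}}=-T\log\tr_{\cF_\Lambda}e^{-(\Hub-\mu\cN)/T}.
\]

\begin{theorem}\label{thm:free}
If $0<T\leq\lambda^2\tau$ and $|\mu|\leq\lambda^2\tau$, then
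\[
|\Omega-\Omega_{\mathrm{Hub}}|\leq C\lambda^C\tau^{3/2}|\Lambda| .
\]
\end{theorem}

The bound is uniform as $T\to0$, so it also applies to the ground state energy. On lattices that are not too large, we can compare individual eigenvalues.

\begin{theorem}\label{thm:spec}
Assume $|\Lambda|\leq\tau^{-1/2}$, and fix the particle number and the total spin. Let $E_1^{\mathrm{Hub}}\leq\dots\leq E_D^{\mathrm{Hub}}$ be the eigenvalues of $\Hub$ in this sector of $\cF_\Lambda$. Let $E_1\leq E_2\leq\dots$ be those of $\cH$ in the same sector of $\cF$. Then
\[
|E_k-E_k^{\mathrm{Hub}}|\leq C\lambda^C\tau^{3/2}|\Lambda|\qquad\text{for all }k\leq D .
\]
\end{theorem}

As an example, Nagaoka's ferromagnetism carries over to the continuum. This should be contrasted with one dimension, where spin-independent forces cannot produce it \cite{LM}.

\begin{cor}\label{cor:nag}
Let $\lambda_1=\lambda_2=\lambda_3=\lambda$ and $v=0$. Fix an even $L\geq4$ and $N=L^3-1$. If $U/\tau$ is fixed and large enough, depending on $L$, then for all sufficiently large $\lambda$ every ground state of $H_N$ has total spin $N/2$.
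\end{cor}

The proofs use the Pauli principle, and the integrability and positivity of $V$. They do not cover bosons, hard cores or attractive interactions, and we do not expect the exponents to be optimal.

\section{The Corrected Observables}

From now on, $X\lesssim Y$ and $X=\cO(Y)$ mean that $|X|\leq C\lambda^CY$, with $C$ depending only on $V_1$. For operators, $|X|$ is replaced by the norm. We write $C_m=m+[-1/2,1/2)^3$ and $\theta_m(x)=e^{-|x-m|}$, with the distance taken on the torus. Both $\sum_m\theta_m(x)$ and $\int\theta_m$ are bounded uniformly in $L$. Let $P$ be the orthogonal projection onto the span of the $w_m$, and let $Q=1-P$.

The next lemma contains all that we need about the periodic potential. It is proved in Appendix \ref{app:orb}.

\begin{lemma}\label{lm:orb}
We have $\tau\leq e^{-\lambda/10}$ and $C^{-1}\lambda^{3/2}\leq\int\Phi_0^4\leq C\lambda^{3/2}$. The $w_m$ are real and belong to $H^1(\bT)$. Moreover:
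\begin{enumerate}
\item[i)] There are real smooth functions $u_m=u_0(\cdot-m)$, supported in the interior of $C_m$, with
\[
\|u_m\|_{C^2}\lesssim1,\qquad |w_m-u_m|\lesssim\tau^{1/2}\theta_m,\qquad \|hu_m\|_\infty\lesssim\tau^{1/2},
\]
and $\int u_m^4=\int\Phi_0^4+\cO(\tau^{1/2})$. In particular, $|w_m|\lesssim\theta_m$.
\item[ii)] $\langle w_m,hw_n\rangle=t_{mn}+\cO(\tau^2e^{-|m-n|})$.
\item[iii)] As distributions, $hw_m=r_m+\operatorname{div}r_m'$, with $|r_m|+|r_m'|\lesssim\tau\theta_m$.
\item[iv)] As quadratic forms, $QhQ\geq\lambda Q$ and $Q(1-\Delta)Q\leq C\,QhQ$.
\end{enumerate}
\end{lemma}

Let $f=1-\omega$ solve $(-2\Delta+V)f=0$ on $\bR^3$, with $f\to1$ at infinity. The following facts are verified in Appendix \ref{app:scat}.

\begin{lemma}\label{lm:scat}
We have $0\leq\omega\leq1$, $\omega\in H^2_{\mathrm{loc}}(\bR^3)$, $\int Vf=8\pi\fa$ and
\[
\int V\leq C\fa,\qquad \omega(x)\leq\frac{C\fa}{|x|},\qquad |\nabla\omega(x)|\leq\frac{C\fa}{|x|^2},\qquad \|\widehat\omega\|_1\leq C .
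\]
\end{lemma}

We use the operator-valued distributions $a_{x\sigma}$, and recall that $\|a(g)\|=\|g\|_2$ for fermions. When spin indices are omitted, integrals include the sum over spins. The interaction on $\cF$ is then
\[
\cV=\frac12\int dx\,dy\,V(x-y)\,\Theta_{xy}^*\Theta_{xy},\qquad \Theta_{xy}=a_ya_x .
\]
We separate the lattice modes from the remaining ones by writing
\[
a_{x\sigma}=b_{x\sigma}+d_{x\sigma},\qquad b_{x\sigma}=\sum_m w_m(x)c_{m\sigma}.
\]
Notice that $\|b_x\|\lesssim1$. The operators $d_x,d_x^*$ commute with even lattice operators and anticommute with odd ones.

For a real kernel $K$, let $J(K)=\int dx\,dy\,K(x,y)\,a_{y\dn}a_{x\up}$. The correlation structure in the cell $C_m$ is described by
\[
k_m(x,y)=\omega(x-y)\,u_m(x)u_m(y).
\]
The orbitals cut off $\omega$ at a fixed distance, and so play the role of the ball in \cite{BCS}. With each site we associate three pair operators,
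\begin{equation}\label{eq:pAB}
p_m=c_{m\dn}c_{m\up},\qquad A_m=J\big(V(x-y)u_m(x)u_m(y)\big),\qquad B_m=J(k_m).
\end{equation}
Then $\cD=\sum_mp_m^*p_m$. The analogue of the Bogoliubov transformation of \cite{BCS} would be $\exp\sum_j(p_j^*B_j-B_j^*p_j)$. We only keep the first order of its action, and of this only the commutators with $p_j,p_j^*$. For a self-adjoint even lattice operator $O$, we thus define
\begin{equation}\label{eq:tilde}
\wt O=O-\sum_{j\in\Lambda}\big(O_jB_j+B_j^*O_j^*\big),\qquad O_j=[O,p_j^*].
\end{equation}

\begin{prop}\label{prop:main}
Under the assumptions of Theorem \ref{thm:dyn}, suppose that the $O^{(m)}$ are self-adjoint. Set $O^{(m)}_t=\alpha_t(O^{(m)})$ and $\rho=1+r+\tau|t|$. Then
\begin{equation}\label{eq:main1}
\frac1{|\Lambda|}\sum_m\big|\langle\psi_t,\wt O^{(m)}_0\psi_t\rangle-\langle\psi,\wt O^{(m)}_t\psi\rangle\big|\lesssim M\tau^{1/2}\rho^7 ,
\end{equation}
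and, for every $s$ between $0$ and $t$,
\begin{equation}\label{eq:main2}
\frac1{|\Lambda|}\sum_m\big|\langle\psi_s,(\wt O^{(m)}_{t-s}-O^{(m)}_{t-s})\psi_s\rangle\big|\lesssim M\tau\rho^3 .
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
Taking real and imaginary parts, we may assume that the $O^{(m)}$ are self-adjoint. The claim follows from \eqref{eq:main1}, and from \eqref{eq:main2} with $s=0$ and $s=t$.
\end{proof}

The next two sections are devoted to Proposition \ref{prop:main}.

\section{The Commutator with the Hamiltonian}

We measure the excitations of $\psi\in\fD$ near the site $m$ by
\begin{equation}\label{eq:eta}
\begin{split}
\eta_m(\psi)^2=\tau\|\psi\|^2&+\int dx\,\theta_m(x)\big(\|d_x\psi\|^2+\|\nabla_xd_x\psi\|^2\big)\\
&+\int dx\,dy\,\theta_m(x)V(x-y)\|\Theta_{xy}\psi\|^2 .
\end{split}
\end{equation}
The inequalities $\tau^{1/2}\|\psi\|\leq\eta_m(\psi)$ and $\fa\leq\tau$ will be used without further mention. The dependence of an even lattice operator on the site $j$ is measured by
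\[
\gamma_j(O)=\sum_\sigma\big(\|[c_{j\sigma},O]\|+\|[c^*_{j\sigma},O]\|\big)=\gamma_j(O^*).
\]
Since $w_m$ and $k_m$ are in $H^1$, lattice operators and $B_m,B_m^*$ are bounded in $H^1$ on each sector with fixed particle number. Their commutators with $\cH$ are understood as forms on $\fD$.

\begin{theorem}\label{thm:comm}
Let $O$ be a self-adjoint even lattice operator, $\psi\in\fD$, $\gamma_j=\gamma_j(O)$ and $\eta_j=\eta_j(\psi)$. Then
\begin{align}
\big|\langle\psi,(\wt O-O)\psi\rangle\big|&\lesssim\sum_j\gamma_j\eta_j^2,\label{eq:comm0}\\
\big|\langle\psi,[\cH,\wt O]\psi\rangle-\langle\psi,[\Hub,O]\psi\rangle\big|&\lesssim\tau^{1/2}\sum_{j,l}(\gamma_j\gamma_l)^{1/2}\,\eta_j^2 .\label{eq:comm1}
\end{align}
\end{theorem}

In our application $\eta_j^2$ is of order $\tau$ on average. The error in \eqref{eq:comm1} is then smaller, by a factor $\tau^{1/2}$, than the energy scale of $\Hub$.

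\subsection{Analysis of the pair operators}

Let $K,K'$ be real kernels supported in $C_m\times C_m$. The anticommutation relations give
\begin{equation}\label{eq:JJ}
[J(K),J(K')^*]=\langle K,K'\rangle-d\Gamma(Z),
\end{equation}
where $Z$ acts in $L^2(C_m;\bC^2)$, $\|Z\|\leq\|K\|_{\mathrm{op}}\|K'\|_{\mathrm{op}}$, and $Z\geq0$ if $K=K'$.

\begin{lemma}\label{lm:pair}
For every even lattice operator $O$ and every $\psi\in\fD$,
\begin{gather}
\int dx\,\theta_m(x)\|a_xO\psi\|^2\lesssim\|O\|^2\big(\|\psi\|+\eta_m(\psi)\big)^2,\label{eq:num}\\
\|A_m\psi\|\lesssim\tau^{1/2}\eta_m(\psi),\qquad
\|B_mO\psi\|+\|B_m^*O\psi\|\lesssim\tau^{1/2}\|O\|\,\eta_m(\psi),\label{eq:AB}\\
\eta_j(B_m\psi)\lesssim\eta_j(\psi)\quad\text{for all }j .\label{eq:etaB}
\end{gather}
\end{lemma}

\begin{proof}
Since $d_x$ commutes with $O$, we have $\|a_xO\psi\|\lesssim\|O\|(\|\psi\|+\|d_x\psi\|)$. This proves \eqref{eq:num}. The bound for $A_m$ follows from Cauchy--Schwarz and $\int V\leq C\fa$.

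Lemma \ref{lm:scat} gives $\sup_x\|k_m(x,\cdot)\|_2\lesssim\fa$, and therefore $\|k_m\|_2\lesssim\fa$. For any $\xi$,
\[
\|B_m\xi\|\leq\int_{C_m}dx\,\|k_m(x,\cdot)\|_2\|a_{x\up}\xi\|\lesssim\fa\Big(\int_{C_m}dx\,\|a_x\xi\|^2\Big)^{1/2}.
\]
By \eqref{eq:JJ}, also $\|B_m^*\xi\|^2\leq\|B_m\xi\|^2+\|k_m\|_2^2\|\xi\|^2$. Choosing $\xi=O\psi$ and using \eqref{eq:num}, we obtain \eqref{eq:AB}.

Finally, the Fourier representation of $\omega$ expresses $B_m$ as an integral, with weight $\widehat\omega(p)$, of products $a_\dn(e^{ip\cdot}u_m)a_\up(e^{-ip\cdot}u_m)$. Hence $\|B_m\|\lesssim\|\widehat\omega\|_1\lesssim1$. Since $B_m$ commutes with all annihilation operators, \eqref{eq:etaB} follows.
\end{proof}

\subsection{Analysis of $[\cH,O]$}

Set $\cQ=d\Gamma(QhQ)$. By part ii) of Lemma \ref{lm:orb},
\begin{equation}\label{eq:onebody}
d\Gamma(h)=\cK+\cQ+\sum_{m,n,\sigma}\varepsilon_{mn}c^*_{m\sigma}c_{n\sigma}+\sum_{m,\sigma}\big(c^*_{m\sigma}D_{m\sigma}+D_{m\sigma}^*c_{m\sigma}\big),
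\end{equation}
where $\varepsilon_{mn}=\cO(\tau^2e^{-|m-n|})$ and $D_{m\sigma}=\int dx\,(r_m(x)d_{x\sigma}-r'_m(x)\cdot\nabla_xd_{x\sigma})$. Part iii) implies
\begin{equation}\label{eq:Dm}
\|D_{m\sigma}\psi\|^2\lesssim\tau^2\int dx\,\theta_m(x)\big(\|d_x\psi\|^2+\|\nabla_xd_x\psi\|^2\big).
\end{equation}

For the interaction, we introduce the on-site part of $\Theta_{xy}$. If $x,y$ carry the spins $\sigma,\sigma'$, we put
\[
\Theta^0_{xy}=\sum_mu_m(x)u_m(y)\,c_{m\sigma'}c_{m\sigma}.
\]
This vanishes for equal spins. Suppose that $V(x-y)\neq0$, so that $|x-y|\leq C\fa$. For $m\neq n$, the supports of $u_m$ and $u_n$ are disjoint, and the $C^1$ bound gives $|u_m(x)u_n(y)|\lesssim\fa\,\theta_m(x)\theta_n(y)$. Together with Lemma \ref{lm:orb} i), this shows that
\begin{equation}\label{eq:bb}
b_yb_x-\Theta^0_{xy}=\sum_{m,n}\zeta_{mn}(x,y)\,c_{n\sigma'}c_{m\sigma},\qquad
|\zeta_{mn}(x,y)|\lesssim\tau^{1/2}\theta_m(x)\theta_n(y).
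\end{equation}

\begin{prop}\label{prop:HO}
For every even lattice operator $O$ and all $\xi,\psi\in\fD$,
\begin{equation}\label{eq:HO}
\begin{split}
\langle\xi,[\cH,O]\psi\rangle=\;&\langle\xi,[\cK,O]\psi\rangle+\sum_j\Big(\langle A_j\xi,[p_j,O]\psi\rangle-\langle[p_j,O^*]\xi,A_j\psi\rangle\Big)\\
&+\cO\Big(\tau^{1/2}\sum_j\gamma_j(O)\,\eta_j(\xi)\eta_j(\psi)\Big).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
Write $\gamma_j=\gamma_j(O)$. In \eqref{eq:onebody}, the operators $\cQ$, $D_{m\sigma}$ and $D^*_{m\sigma}$ commute with $O$. The commutator of the third term with $O$ has norm $\cO(\tau^2\sum_j\gamma_j)$. By \eqref{eq:Dm}, the contribution of the last term is
\[
\cO\Big(\tau\sum_j\gamma_j\big(\eta_j(\xi)\|\psi\|+\|\xi\|\eta_j(\psi)\big)\Big).
\]
Both can be included in the error in \eqref{eq:HO}.

For the interaction, we have the identity
\begin{equation}\label{eq:VO}
\langle\xi,[\cV,O]\psi\rangle=\frac12\int dx\,dy\,V(x-y)\Big(\langle\Theta_{xy}\xi,[\Theta_{xy},O]\psi\rangle-\langle[\Theta_{xy},O^*]\xi,\Theta_{xy}\psi\rangle\Big).
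\end{equation}
If we replace $\Theta_{xy}$ by $\Theta^0_{xy}$ inside the two commutators, the two configurations of opposite spins contribute equally, and we obtain the sum on the first line of \eqref{eq:HO}. To estimate the difference, we use
\[
[\Theta_{xy}-\Theta^0_{xy},O]=[b_yb_x-\Theta^0_{xy},O]+[b_y,O]d_x-[b_x,O]d_y .
\]
Since $\|[b_x,O]\|\lesssim\sum_j\gamma_j\theta_j(x)$, we find with \eqref{eq:bb} that, whenever $V(x-y)\neq0$,
\[
\|[\Theta_{xy}-\Theta^0_{xy},O]\psi\|\lesssim\sum_j\gamma_j\theta_j(x)\big(\tau^{1/2}\|\psi\|+\|d_x\psi\|+\|d_y\psi\|\big).
\]
We multiply by $V(x-y)\|\Theta_{xy}\xi\|$ and apply Cauchy--Schwarz with the weight $\theta_j(x)V(x-y)$. As $\int V\leq C\fa$, the result is $\cO(\fa^{1/2}\sum_j\gamma_j\eta_j(\xi)\eta_j(\psi))$. The second term in \eqref{eq:VO} is treated in the same way, with $\xi$ and $\psi$ exchanged.
\end{proof}

The commutator $[\Hub,O]$ is given exactly by the first line of \eqref{eq:HO}, with $A_j$ replaced by $Up_j$. It remains to show that $A_j-Up_j$ is itself close to a commutator with $\cH$.

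\subsection{Analysis of $[B_m,\cH]$}

We first note that, by Lemmas \ref{lm:orb} and \ref{lm:scat},
\begin{equation}\label{eq:Vf}
\int dx\,dy\,(Vf)(x-y)\,u_m(x)^2u_m(y)^2=8\pi\fa\int u_m^4+\cO(\fa^2)=U+\cO(\tau^{3/2}).
\end{equation}

\begin{prop}\label{prop:BH}
For every even lattice operator $O$ and every $\psi\in\fD$, with $\eta_j=\eta_j(\psi)$,
\begin{equation}\label{eq:BH}
\begin{split}
\langle\psi,[OB_m,\cH]\psi\rangle=\;&\langle\psi,O(A_m-Up_m)\psi\rangle\\
&+\cO\Big(\tau^{1/2}\|O\|\eta_m^2+\tau^{1/2}\sum_j\gamma_j(O)(\eta_j^2+\eta_m^2)\Big).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
We write $[OB_m,\cH]=O[B_m,\cH]+[O,\cH]B_m$, and $u=u_m$. The anticommutation relations give
\begin{equation}\label{eq:BHexact}
[B_m,\cH]=J\big((h_x+h_y+V(x-y))k_m\big)+Y_m,
\end{equation}
where
\[
Y_m=\sum_\sigma\int dx\,dy\,dz\,k_m(x,y)\big(V(x-z)+V(y-z)\big)\,a^*_{z\sigma}a_{z\sigma}a_{y\dn}a_{x\up}.
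\]
The scattering equation reads $-2\Delta\omega+V\omega=V$. It follows that
\begin{equation}\label{eq:cancel}
(h_x+h_y+V(x-y))k_m=V(x-y)u(x)u(y)+R(x,y),
\end{equation}
with
\[
\begin{split}
R(x,y)=\;&\omega(x-y)\big((hu)(x)u(y)+u(x)(hu)(y)\big)\\
&-2\nabla\omega(x-y)\cdot\big(\nabla u(x)\,u(y)-u(x)\nabla u(y)\big).
\end{split}
\]
Thus $[B_m,\cH]=A_m+J(R)+Y_m$.

The last bracket in $R$ is $\cO(|x-y|)$. Hence $|R(x,y)|\lesssim\fa/|x-y|$ and, since $R$ is supported in $C_m\times C_m$, we have $\|R\|_2\lesssim\fa$. We test \eqref{eq:cancel} against $u\otimes u$ and move $h_x+h_y$ onto the test function. With $\|hu\|_2\lesssim\tau^{1/2}$ and \eqref{eq:Vf}, we get
\begin{equation}\label{eq:Ruu}
\begin{split}
\langle u\otimes u,R\rangle&=\langle(h_x+h_y)u\otimes u,k_m\rangle-\int dx\,dy\,(Vf)(x-y)u(x)^2u(y)^2\\
&=-U+\cO(\tau^{3/2}).
\end{split}
\end{equation}
In $J(R)$, we insert $a_ya_x=b_yb_x+a_yd_x-b_xd_y$. In the last two terms we first integrate over the variable of the left factor, which produces a bounded operator. Applied to $\psi$, these terms therefore have norm $\cO(\|R\|_2\eta_m)=\cO(\tau\eta_m)$. On $C_m$ we have $w_n=\delta_{nm}u+\cO(\tau^{1/2}\theta_n)$. By \eqref{eq:Ruu}, the term with $b_yb_x$ equals $-Up_m+\cO(\tau^{3/2})$. We conclude that
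\[
\|(J(R)+Up_m)\psi\|\lesssim\tau\eta_m .
\]

In the part of $Y_m$ containing $V(x-z)$ we first integrate over $y$, and in the other part over $x$. Using $\sup_x\|k_m(x,\cdot)\|_2\lesssim\fa$, Cauchy--Schwarz and \eqref{eq:num}, we obtain
\[
\begin{split}
|\langle O^*\psi,Y_m\psi\rangle|&\lesssim\fa\int_{C_m}dx\int dz\,V(x-z)\,\|a_zO^*\psi\|\,\|a_za_x\psi\|\\
&\lesssim\fa^{3/2}\|O\|(\|\psi\|+\eta_m)\eta_m .
\end{split}
\]
Altogether,
\[
\langle\psi,O[B_m,\cH]\psi\rangle=\langle\psi,O(A_m-Up_m)\psi\rangle+\cO(\tau^{1/2}\|O\|\eta_m^2).
\]

To bound $\langle\psi,[O,\cH]B_m\psi\rangle$, we apply Proposition \ref{prop:HO} to the vectors $\psi$ and $B_m\psi$. Write $\gamma_j=\gamma_j(O)$. By \eqref{eq:etaB}, the error in \eqref{eq:HO} is $\cO(\tau^{1/2}\sum_j\gamma_j\eta_j^2)$. For the explicit terms, we use $\|[\cK,O]\|\lesssim\tau\sum_j\gamma_j$, the bounds \eqref{eq:AB} and $[A_j,B_m]=0$:
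\begin{align*}
|\langle\psi,[\cK,O]B_m\psi\rangle|&\lesssim\tau\sum_j\gamma_j\eta_m^2,\\
|\langle A_j\psi,[p_j,O]B_m\psi\rangle|&\lesssim\tau\gamma_j\eta_j\eta_m,\\
|\langle[p_j,O^*]\psi,A_jB_m\psi\rangle|=|\langle B_m^*[p_j,O^*]\psi,A_j\psi\rangle|&\lesssim\tau\gamma_j\eta_j\eta_m .
\end{align*}
This proves \eqref{eq:BH}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comm}}

Since $\|O_j\|\leq\gamma_j$, the bound \eqref{eq:comm0} follows from \eqref{eq:AB}. Next, we observe that
\begin{equation}\label{eq:gg}
\gamma_l(O_j)\leq C(\gamma_j\gamma_l)^{1/2}.
\end{equation}
Indeed, $\gamma_l(O_j)\leq C\|O_j\|\leq C\gamma_j$ for all $l$. For $l\neq j$, the operators $c_{l\sigma},c_{l\sigma}^*$ commute with $p_j^*$, and the Jacobi identity also gives $\gamma_l(O_j)\leq2\gamma_l$.

Let $z_j=\langle\psi,O_j(A_j-Up_j)\psi\rangle$. As $O_j^*=[p_j,O]$, Proposition \ref{prop:HO} yields
\[
\langle\psi,[\cH-\Hub,O]\psi\rangle=\sum_j(\bar z_j-z_j)+\cO\Big(\tau^{1/2}\sum_j\gamma_j\eta_j^2\Big).
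\]
Proposition \ref{prop:BH}, applied to $O_jB_j$ and combined with \eqref{eq:gg}, yields
\[
\sum_j\langle\psi,[\cH,O_jB_j+B_j^*O_j^*]\psi\rangle=\sum_j(\bar z_j-z_j)+\cO\Big(\tau^{1/2}\sum_{j,l}(\gamma_j\gamma_l)^{1/2}\eta_j^2\Big).
\]
Subtracting the two equations, we obtain \eqref{eq:comm1}. \qed

\section{Bounds on Excitations and on Propagation}

To apply Theorem \ref{thm:comm}, we have to control $\eta_j$ along the continuum evolution and $\gamma_j$ along the Hubbard evolution. We begin with $\eta_j$.

\begin{lemma}\label{lm:apriori}
We have
\begin{equation}\label{eq:low}
d\Gamma(h)\geq\cK+\tfrac12\cQ-C\lambda^C\tau^2|\Lambda|
\end{equation}
and, for all $\psi\in\fD$,
\begin{equation}\label{eq:sumeta}
\sum_m\eta_m(\psi)^2\leq C\langle\psi,(\cQ+\cV+\tau|\Lambda|)\psi\rangle .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lm:orb} iv), $\int dx\,(\|d_x\psi\|^2+\|\nabla_xd_x\psi\|^2)\leq C\langle\psi,\cQ\psi\rangle$. Since $\sum_m\theta_m\leq C$, this proves \eqref{eq:sumeta}. The third term in \eqref{eq:onebody} has norm $\cO(\tau^2|\Lambda|)$. By \eqref{eq:Dm}, the expectation of the last term is $\cO(\tau|\Lambda|^{1/2}\|\psi\|\langle\psi,\cQ\psi\rangle^{1/2})$. This implies \eqref{eq:low}.
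\end{proof}

For $\gamma_j$, we use the Lieb--Robinson bound for lattice fermions \cite{NSY}, in the following form. Suppose that $\alpha_t$ is generated by a sum of even on-site and nearest-neighbor terms on $\Lambda$, each with norm at most $J_0$. If $O$ is even and supported in $X$, then
\begin{equation}\label{eq:LR}
\gamma_j(\alpha_t(O))\leq C\|O\|\,|X|\,e^{CJ_0|t|-\operatorname{dist}(j,X)},
\end{equation}
with a constant independent of $L$. For $\Hub$, we have $J_0\lesssim\tau$.

\begin{proof}[Proof of Proposition \ref{prop:main}]
Since $\|\cK\|\lesssim\tau|\Lambda|$, Lemma \ref{lm:apriori} and the conservation of energy give
\begin{equation}\label{eq:etat}
\frac1{|\Lambda|}\sum_j\eta_j(\psi_s)^2\lesssim M\tau\qquad\text{for all }s\in\bR .
\end{equation}
Let $g(n)=\min\{1,e^{C\lambda^C\rho-|n|/2}\}$, with $C$ large enough. Then $\sum_ng(n)\lesssim\rho^3$. The operator $[\Hub,O^{(m)}]$ is supported in the ball of radius $r+1$ around $m$, and has norm $\cO(\tau\rho^3)$. From \eqref{eq:LR} and the trivial bound $\gamma_j(O)\leq8\|O\|$, we obtain for $|s|\leq|t|$
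\begin{equation}\label{eq:gam}
\gamma_j(O^{(m)}_s)\lesssim g(j-m)^2,\qquad \gamma_j(\partial_sO^{(m)}_s)\lesssim\tau\rho^3g(j-m)^2 .
\end{equation}
The bound \eqref{eq:main2} now follows from \eqref{eq:comm0}, \eqref{eq:etat} and \eqref{eq:gam}.

To prove \eqref{eq:main1}, we consider $F_m(s)=\langle\psi_s,\wt O^{(m)}_{t-s}\psi_s\rangle$. This function is differentiable, because $\psi_s$ is continuous in $H^1$ and continuously differentiable in $H^{-1}$. Put $O=O^{(m)}_{t-s}$ and $X=\partial_sO=-i[\Hub,O]$. The map \eqref{eq:tilde} is real-linear, so that
\[
F_m'(s)=i\langle\psi_s,([\cH,\wt O]-[\Hub,O])\psi_s\rangle+\langle\psi_s,(\wt X-X)\psi_s\rangle .
\]
Theorem \ref{thm:comm} and \eqref{eq:gam} imply
\[
|F_m'(s)|\lesssim\tau^{1/2}\rho^3\sum_jg(j-m)\,\eta_j(\psi_s)^2 .
\]
By \eqref{eq:etat}, the average of the right side over $m$ is $\cO(M\tau^{3/2}\rho^6)$. We integrate over $s$ and use $\tau|t|\leq\rho$.
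\end{proof}

\section{Comparison with the Hubbard model in equilibrium}

To prove Theorems \ref{thm:free} and \ref{thm:spec}, we switch off the short-range correlations gradually, and compensate for this with a lattice interaction. For $0\leq s\leq1$, let
\begin{equation}\label{eq:Hs}
\cH_s=d\Gamma(h)+\frac12\int dx\,dy\,V(x-y)\,(\Theta_{xy}-s\Theta^0_{xy})^*(\Theta_{xy}-s\Theta^0_{xy})+(2s-s^2)U\cD .
\end{equation}
These operators commute with $\cN$ and with the total spin, and $\cH_0=\cH$. Define
\[
U_0=\int dx\,dy\,V(x-y)u_0(x)^2u_0(y)^2,\qquad \nu_s=s^2U_0+(2s-s^2)U .
\]
Both numbers are $\cO(\tau)$. Since the $u_n$ have disjoint supports, expanding the square gives
\begin{equation}\label{eq:Hs2}
\cH_s-\cH=\sum_n\big(\nu_sp_n^*p_n-s\,p_n^*A_n-s\,A_n^*p_n\big).
\end{equation}
For fixed values of the parameters, this operator and its derivative in $s$ are bounded by a multiple of $\cN+1$.

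The second term in \eqref{eq:Hs} is non-negative, and it is also bounded below by $\cV/2-U_0\cD$. Let $\cN_\Lambda=\sum_{m,\sigma}c^*_{m\sigma}c_{m\sigma}$, so that $0\leq\cN-\cN_\Lambda\leq\cQ/\lambda$. From \eqref{eq:low} we obtain, for $|\mu|\leq\lambda^2\tau$,
\begin{align}
\cH_s-\mu\cN&\geq\tfrac14\cQ+\tfrac12\cV-C\lambda^C\tau|\Lambda|,\label{eq:lows}\\
\cH_1-\mu\cN&\geq\Hub-\mu\cN_\Lambda+\tfrac14\cQ-C\lambda^C\tau^2|\Lambda|.\label{eq:low1}
\end{align}
On the other hand, $d_x\xi=0$ for $\xi\in\cF_\Lambda$. By \eqref{eq:onebody} and \eqref{eq:bb}, every normalized $\xi\in\cF_\Lambda$ satisfies
\begin{equation}\label{eq:compress}
\langle\xi,\cH_s\xi\rangle=\cO(\tau|\Lambda|),\qquad
\langle\xi,\cH_1\xi\rangle=\langle\xi,\Hub\xi\rangle+\cO(\tau^2|\Lambda|).
\end{equation}
Thus $\cH_1$ can be compared directly with $\Hub$. The next proposition allows us to pass from $s=0$ to $s=1$.

\begin{prop}\label{prop:HF}
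If $\psi\in\fD$ is an eigenvector of $\cH_s$, then
\[
|\langle\psi,(\partial_s\cH_s)\psi\rangle|\lesssim\tau^{1/2}\sum_m\eta_m(\psi)^2 .
\]
\end{prop}

\begin{proof}
We write $\langle X\rangle=\langle\psi,X\psi\rangle$ and $\eta_m=\eta_m(\psi)$, and we evaluate the identity $\langle[p_m^*B_m,\cH_s]\rangle=0$. Proposition \ref{prop:BH}, with $O=p_m^*$, gives
\[
\langle[p_m^*B_m,\cH]\rangle=\langle p_m^*A_m\rangle-U\langle p_m^*p_m\rangle+\cO(\tau^{1/2}\eta_m^2).
\]
Since $B_m$ commutes with $A_n^*$ for $n\neq m$, we find from \eqref{eq:Hs2} that
\begin{equation}\label{eq:extra}
\begin{split}
[p_m^*B_m,\cH_s-\cH]=\;&-s\,p_m^*[B_m,A_m^*]p_m+\sum_np_m^*[B_m,p_n^*](\nu_sp_n-sA_n)\\
&-s\sum_np_n^*[p_m^*,A_n]B_m+(\nu_sp_m^*-sA_m^*)[p_m^*,p_m]B_m .
\end{split}
\end{equation}
The kernels of $A_m$ and $B_m$ are symmetric and have operator norm $\cO(\tau)$. For such a kernel $K$, the commutator $[J(K),c^*_{n\sigma}]$ is, up to a sign, the annihilation operator for $Kw_n$ with the opposite spin. Hence
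\[
\|[B_m,p_n^*]\|+\|[p_m^*,A_n]\|\lesssim\tau e^{-|m-n|}.
\]
With \eqref{eq:AB}, the last three terms in \eqref{eq:extra} have expectation $\cO(\tau\sum_ne^{-|m-n|}(\eta_m^2+\eta_n^2))$.

For the first term we use \eqref{eq:JJ}. By \eqref{eq:Vf}, the scalar product of the two kernels is $U_0-U+\cO(\tau^{3/2})$. Moreover $\|Z\|\lesssim\tau^2$, so that $\langle p_m^*d\Gamma(Z)p_m\rangle=\cO(\tau\eta_m^2)$ by \eqref{eq:num}. Collecting all terms and summing over $m$, we arrive at
\[
\sum_m\langle p_m^*A_m\rangle=\big(U+s(U_0-U)\big)\langle\cD\rangle+\cO\Big(\tau^{1/2}\sum_m\eta_m^2\Big).
\]
The claim follows, because
\[
\partial_s\cH_s=2\big(U+s(U_0-U)\big)\cD-\sum_m(p_m^*A_m+A_m^*p_m).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
We identify $\cF$ with $\cF_\Lambda\otimes\cF_Q$, where $\cF_Q$ is the Fock space over the range of $Q$. By Lemma \ref{lm:orb} iv) and the min-max principle,
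\begin{equation}\label{eq:trQ}
\log\tr_{\cF_Q}e^{-\cQ/(8T)}\leq Ce^{-\lambda/(16T)}\tr e^{-(1-\Delta)/C}\leq CT|\Lambda| .
\end{equation}
Let $\Omega_s(T)$ be defined like $\Omega$, with $\cH_s$ in place of $\cH$. From \eqref{eq:low1} and \eqref{eq:trQ} we obtain a lower bound on $\Omega_1(T)$. Restricting to $\cF_\Lambda$ and using \eqref{eq:compress} gives the matching upper bound. Thus
\begin{equation}\label{eq:Om1}
\Omega_1(T)=\Omega_{\mathrm{Hub}}+\cO(\tau^2|\Lambda|).
\end{equation}

Let $\langle\cdot\rangle_s$ be the Gibbs state of $\cH_s-\mu\cN$ at temperature $T$. Using it as a trial state at temperature $2T$, we find
\[
\langle\cH_s-\mu\cN\rangle_s\leq2\Omega_s(T)-\Omega_s(2T)\leq C\lambda^C\tau|\Lambda| .
\]
Here $\Omega_s(T)\leq0$, because the vacuum has energy zero, while $\Omega_s(2T)$ is bounded below by \eqref{eq:lows} and \eqref{eq:trQ}. It follows from \eqref{eq:lows} that $\langle\cQ+\cV\rangle_s\lesssim\tau|\Lambda|$.

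The Gibbs state is a mixture of eigenvectors of $\cH_s$ with fixed particle numbers. Proposition \ref{prop:HF} and \eqref{eq:sumeta} therefore imply
\[
|\partial_s\Omega_s(T)|=|\langle\partial_s\cH_s\rangle_s|\lesssim\tau^{3/2}|\Lambda| .
\]
We integrate over $s\in[0,1]$ and use \eqref{eq:Om1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
In the given sector, $\cH_s$ is an analytic family with compact resolvent. Its ordered eigenvalues $E_k(s)$ are continuous and piecewise analytic, and $E_k'(s)=\langle\psi,(\partial_s\cH_s)\psi\rangle$ for a suitable normalized eigenvector $\psi$. For $k\leq D$, the min-max principle and \eqref{eq:compress} give $E_k(s)\leq C\lambda^C\tau|\Lambda|$. By \eqref{eq:lows}, \eqref{eq:sumeta} and Proposition \ref{prop:HF}, we get $|E_k'(s)|\lesssim\tau^{3/2}|\Lambda|$.

It remains to consider $s=1$. The upper bound $E_k(1)\leq E_k^{\mathrm{Hub}}+C\lambda^C\tau^2|\Lambda|$ follows from \eqref{eq:compress}. The operator $\Hub+\cQ/4$ leaves $\cF_\Lambda$ invariant. On the orthogonal complement it is at least $\lambda/4-\|\Hub\|$, and this exceeds $\|\Hub\|$, because $\|\Hub\|\lesssim\tau|\Lambda|\leq\tau^{1/2}$. Its lowest $D$ eigenvalues in the sector are therefore the $E_k^{\mathrm{Hub}}$. The lower bound now follows from \eqref{eq:low1} with $\mu=0$.
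\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nag}]
Consider the Hubbard model on the bipartite cubic lattice $\Lambda$, with $|\Lambda|-1$ particles and with double occupancy forbidden. By Nagaoka's theorem \cite{N,Ta}, all its ground states have spin $N/2$. As $U/\tau\to\infty$, the lowest eigenvalue of $\Hub/\tau$ in each spin sector converges to that of this model. For fixed large $U/\tau$, the lowest eigenvalue of $\Hub$ with spin $N/2$ thus lies below those of the other sectors by at least $\delta\tau$, with $\delta>0$ independent of $\lambda$. For large $\lambda$, the condition \eqref{eq:regime} holds and the error in Theorem \ref{thm:spec} is smaller than $\delta\tau/2$.
\end{proof}

\appendix

\section{Properties of the Scattering Solution}\label{app:scat}

\begin{proof}[Proof of Lemma \ref{lm:scat}]
By scaling, $\omega(x)=\omega_1(x/\fa)$, and it is enough to consider $\fa=1$. The maximum principle gives $0\leq f\leq1$, and the scattering equation can be written as
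\[
\omega=\frac1{8\pi|\cdot|}*(V_1f).
\]
The identity $\int V_1f=8\pi$ expresses that the scattering length is one. Since $V_1f$ is bounded and compactly supported, the pointwise bounds and the local $H^2$ regularity follow. Finally, $\widehat{V_1f}\in L^2\cap L^\infty$, so that $\widehat\omega(p)=\widehat{V_1f}(p)/(2p^2)$ is integrable. Its $L^1$ norm is invariant under scaling.
\end{proof}

\section{Properties of the Orbitals}\label{app:orb}

We first consider one direction and drop the index $i$. Thus $q(x)=\lambda^2\sin^2(\pi x)$, the function $\ph$ is even, and $\ph''=(q-e)\ph$ on $(-1,1)$.

On $(-1/2,1/2)$, with Dirichlet or Neumann conditions, the two lowest eigenvalues of $-d^2/dx^2+q$ are
\begin{equation}\label{eq:harm}
(\pi+o(1))\lambda\qquad\text{and}\qquad(3\pi+o(1))\lambda .
\end{equation}
This is the usual harmonic approximation. After setting $x=(\pi\lambda)^{-1/2}y$ and dividing by $\pi\lambda$, the potential converges locally uniformly to $y^2$ and is bounded below by $4y^2/\pi^2$. Hence \eqref{eq:harm} follows by compactness and the min-max principle. In particular, $0<e\leq(\pi+o(1))\lambda$. Therefore $\|\ph\|_\infty^2\leq2\|\ph'\|_2\leq C\lambda^{1/2}$, and the differential equation gives $\|\ph\|_{C^2(-1,1)}\lesssim1$.

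\begin{lemma}\label{lm:1d}
For large $\lambda$, we have $\tau\lesssim e^{-\lambda/8}$ and $\ph(y)\ph(1-y)\leq\tau/2$ for $0\leq y\leq1$. Moreover,
\begin{equation}\label{eq:tail}
\ph(x)+|\ph'(x)|\lesssim\tau^{1/2}\qquad\text{for }1/2-1/\lambda\leq|x|<1 .
\end{equation}
\end{lemma}

\begin{proof}
The functions $\ph(y)$ and $\ph(1-y)$ solve the same equation on $(0,1)$. Their Wronskian is constant, and evaluating it at $y=0$ gives
\begin{equation}\label{eq:wr}
-\ph(y)\ph'(1-y)-\ph'(y)\ph(1-y)=\tau .
\end{equation}
In particular, $\tau=-2\ph(1/2)\ph'(1/2)$, so that $\ph'(1/2)<0$. On $[0,1/2]$, the function $\ph$ is first concave and then convex, and $\ph'(0)=0$. Hence it is decreasing there. Integrating \eqref{eq:wr}, we obtain
\[
\frac{\ph(1-y)}{\ph(y)}=\tau\int_0^y\frac{dy'}{\ph(y')^2}.
\]
For $y\leq1/2$, monotonicity gives $\ph(y)\ph(1-y)\leq\tau/2$, and the case $y\geq1/2$ follows by symmetry.

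The quotient above is increasing and equals one at $y=1/2$. Therefore $\ph^2\leq\tau/2$ on $[1/2,1]$. Since $|\ph''|\leq\lambda^2\ph$, also $|\ph'|\lesssim\tau^{1/2}$ there. Gronwall's lemma for $\lambda\ph+|\ph'|$ extends these bounds over a distance $1/\lambda$, which proves \eqref{eq:tail}.

Finally, $q-e\geq\lambda^2/4$ on $[1/4,3/4]$. By comparison, $\ph(1/2)\leq\|\ph\|_\infty/\cosh(\lambda/8)$, and hence $\tau\lesssim e^{-\lambda/8}$.
\end{proof}

Since $\int q\ph^2\leq C\lambda$, Lemma \ref{lm:1d} shows that half of the mass of $\ph^2$ lies in $|x|\leq C\lambda^{-1/2}$. Together with the bound on $\|\ph\|_\infty$, this gives $C^{-1}\lambda^{1/2}\leq\int\ph^4\leq C\lambda^{1/2}$. The proof of the lemma also shows that $\ph(0)=\|\ph\|_\infty\geq2^{-1/2}$. As a distribution on $\bR$,
\begin{equation}\label{eq:delta}
\Big(-\frac{d^2}{dx^2}+q-e\Big)\ph=-\frac{\tau}{\ph(0)}\,(\delta_1+\delta_{-1}).
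\end{equation}

\begin{proof}[Proof of Lemma \ref{lm:orb}]
We return to three dimensions. The bounds on $\tau$ and $\int\Phi_0^4$ follow from the one-dimensional ones. The matrix $G$ is the tensor product of three matrices $1+\epsilon_iS$, where $S$ is the adjacency matrix of $\bZ/L\bZ$ and $0\leq\epsilon_i\leq\tau/2$ by Lemma \ref{lm:1d}. Expanding their inverse square roots in powers of $\epsilon_iS$, we find
\begin{equation}\label{eq:G}
|(G^{-1/2})_{mn}-\delta_{mn}|\leq C\tau e^{-2|m-n|}.
\end{equation}
In particular, $|w_m-\Phi_m|\lesssim\tau\theta_m$.

To prove i), choose $\chi\in C_c^\infty(-1/2,1/2)$ with $0\leq\chi\leq1$, $\|\chi\|_{C^2}\lesssim1$, and $\chi(x)=1$ for $|x|\leq1/2-1/\lambda$. Set $u_0(x)=\prod_i(\chi\ph_i)(x^i)$. The functions $(1-\chi)\ph_i$ and $\chi''\ph_i+2\chi'\ph_i'$ are $\cO(\tau^{1/2})$ by \eqref{eq:tail}. This implies all statements in i).

By \eqref{eq:delta}, the matrix of the $i$-th one-dimensional operator between the integer translates of $\ph_i$ is exactly $-\tau_iS$. Also, $\int\Phi_m\Phi_n\leq\tau/2$ for $m\neq n$. Hence $\langle\Phi_m,h\Phi_n\rangle=t_{mn}+\cO(\tau^2)$, and this matrix element vanishes unless $|m-n|_\infty\leq1$. With \eqref{eq:G}, we obtain ii).

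For iii), we write $\delta_0=\kappa'+1_{[0,1]}$, with $\kappa(x)=(1-x)1_{[0,1]}(x)$. Then \eqref{eq:delta} gives the required representation for $h\Phi_m$, and \eqref{eq:G} transfers it to $hw_m$.

It remains to prove iv), for which we can ignore spin. By Neumann bracketing on the cells and \eqref{eq:harm}, the $(|\Lambda|+1)$-th eigenvalue of $h$ is at least $(2\pi-o(1))\lambda\geq3\lambda$. Let $\xi\in H^1(\bT)$ be normalized, with $P\xi=0$. By the min-max principle, there is a unit vector $\zeta+z\xi$, with $\zeta$ in the range of $P$ and $|z|\leq1$, on which $h$ has expectation at least $3\lambda$. Parts ii) and iii) give $\langle\zeta,h\zeta\rangle=\cO(\tau)$ and $\langle\xi,h\zeta\rangle=\cO(\tau\|\xi\|_{H^1})$. Thus
\[
3\lambda\leq|z|^2\langle\xi,h\xi\rangle+C\lambda^C\tau\|\xi\|_{H^1},\qquad
\|\xi\|_{H^1}^2\leq\langle\xi,h\xi\rangle+C\lambda ,
\]
where the second inequality follows from $e_i\leq C\lambda$. For large $\lambda$, these two inequalities exclude $\langle\xi,h\xi\rangle\leq\lambda$. The second one then shows that $\|\xi\|^2_{H^1}\leq C\langle\xi,h\xi\rangle$.
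\end{proof}

\end{document}
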